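\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Zar}{\mathrm{Zar}}

\title[Approximation and forms in many variables]{Approximation without uniformity and forms in many variables over function fields}
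\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By classical theorems of Brauer, Peck and Birch, a form in sufficiently many variables has a nontrivial zero over a $p$-adic field, over a totally imaginary number field and, if its degree is odd, over any number field. Work on the corresponding question for function fields has concentrated on quadratic forms.

We prove that all three theorems hold over every extension of finite transcendence degree. The proof rests on an approximation theorem for compact sets of valuations, in which the uniformity and independence hypotheses of Anscombe, Dittmann and Fehm are traded for a bounded number of approximating points.
\end{abstract}

\maketitle

\section{Introduction}

Let $d_1,\dots,d_h$ be positive integers and let $k$ be a field satisfying one of the following conditions:
\begin{enumerate}
\item[(P)] $k$ is a finite extension of $\Q_p$.
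\item[(C)] $k$ is a totally imaginary number field.
\item[(O)] $k$ is a number field and $d_1,\dots,d_h$ are odd.
\end{enumerate}
Our point of departure is the classical theorem on forms in many variables.

\begin{theorem}[Brauer 1945, Peck 1949, Birch 1957\footnote{See \cite{Brauer}, \cite{Peck} and \cite{Birch57} for (P), (C) and (O), respectively.}]\label{thm:classical}
There exists $N$ such that any forms of degrees $d_1,\dots,d_h$ over $k$ in at least $N$ variables have a common nontrivial zero in $k$.
\end{theorem}

Over finite and algebraically closed fields, such statements pass to function fields by the method of Tsen and Lang \cite{Lang}: one takes the unknowns to be polynomials of large degree and compares coefficients. This needs a bound $N$ that is linear in $h$. No such bound is available in general in Theorem \ref{thm:classical}, and $\Q_p$ is not even $C_i$ for any $i$ \cite{AK}. For quadratic forms the difficulty has been overcome.

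\begin{theorem}[Leep 2013\footnote{See \cite{Leep}, which builds on \cite{HB}. The case $n=1$, $p\neq2$ is due to Parimala and Suresh \cite{PS}, with another proof by patching in \cite{HHK}.}]
Over a field of transcendence degree $n$ over $\Q_p$, every quadratic form in more than $2^{n+2}$ variables has a nontrivial zero.
\end{theorem}

For quadratic forms over function fields over number fields, see \cite{LPS}. These works use Springer's theorem, Galois cohomology, or the fact that quadrics are homogeneous spaces, none of which applies to a general hypersurface. We know of no earlier result for forms of arbitrary degree, even over $\Q_p(t)$ or $\Q(t)$. Our main result is the following.

\begin{theorem}\label{thm:main}
Assume {\rm (P)}, {\rm (C)} or {\rm (O)}, and let $n\geq0$. There exists $N$ such that over every field $K$ of transcendence degree at most $n$ over $k$, any forms of degrees $d_1,\dots,d_h$ in at least $N$ variables have a common nontrivial zero. In case {\rm (P)}, $N$ depends only on $n,d_1,\dots,d_h$.
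\end{theorem}

In particular, Birch's theorem on forms of odd degree holds over every finitely generated field, the case of positive characteristic being covered by Tsen--Lang theory. Our bounds are very large, and we claim nothing new for quadratic forms.

Over the completions of $K$, zeros are comparatively easy to find. The problem is to approximate infinitely many local solutions at once. The closest earlier result on this is the following.

\begin{theorem}[Anscombe--Dittmann--Fehm 2019\footnote{This is a special case of \cite[Corollary 7.9]{ADF}, in the numbering of the first arXiv version.}]\label{thm:ADF}
Let $S$ be a set of nontrivial valuations on a field $K$, and let $f$ be a tuple of polynomials over $K$ such that each $v\in S$ admits a point $y$ with $v(f(y))>0$.
\begin{enumerate}
\item[(U)] Assume that some monic polynomial of degree at least $2$ is integral, with no zero in the residue field, at every $v\in S$.
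\item[(T)] Assume that $S$ is compact in the constructible topology.
\item[(I)] Assume that the elements of $S$ are pairwise independent.
\end{enumerate}
Then there exists a point $x$ with $v(f(x))>0$ for all $v\in S$.
\end{theorem}

Those authors explain why their approximation theorems need a condition like (U), and they ask what could replace (I) here \cite[Remark 7.10]{ADF}. Both conditions fail for the set of all valuations above $p$ on a $p$-adic function field. We show that both can be removed if one accepts a small loss of precision and a bounded number of points $x$. The general statement is Theorem \ref{thm:approx}, of which we quote one instance.

\begin{theorem}\label{thm:instance}
Let $K$ be finitely generated of transcendence degree $n$ over $\Q_p$. Let $S$ be a set of valuations on $K$ extending the $p$-adic valuation, and let $f$ be a tuple of polynomials over $K$.
\begin{enumerate}
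\item[(T)] Assume that $S$ is compact in the Zariski topology.
\item[(B)] Assume that $f$ has coefficients in $\OO_v[1/p]$ for every $v\in S$.
\item[(L)] Assume that each $v\in S$ admits a point $y$ over $\OO_v[1/p]$ with $v(f(y))\geq v(p)$.
\end{enumerate}
Then there exist points $x_1,\dots,x_{n+1}$ such that each $v\in S$ satisfies $v(f(x_g))>0$ for some $g$.
\end{theorem}

For a diagonal form in many variables, several points are as good as one, because each point can be given its own set of variables.

The approximation theorem is proved in Sections \ref{sec:space} and \ref{sec:approx}. In Sections \ref{sec:complete} and \ref{sec:padic} we combine it with Hensel's lemma to treat case (P). In Section \ref{sec:proj} we use it again to reduce (C) and (O) to nondegenerate diagonal forms over a polynomial ring.

These forms are handled by the circle method in Sections \ref{sec:sums} and \ref{sec:number}. The number of variables must not depend on the degree of the unknown polynomials. Bounds linear in the number of equations were obtained by Rydin Myerson \cite{RM}, but his nondegeneracy hypothesis fails for our systems. We use instead the decoupling theorem of Guo, Oh, Zhang and Zorin-Kranich \cite{GOZZ}, and an induction on the degree modelled on Linnik's solution of Waring's problem \cite{Linnik}.

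\section{The space of valuations}\label{sec:space}

Let $R$ be a field or a Dedekind domain, and let $K$ be a finitely generated extension of its fraction field. Let $r$ be the sum of $\dim R$ and the transcendence degree of this extension.

We write $\Zar(K/R)$ for the space of valuations $v$ on $K$ with $R\subseteq\OO_v$, with the Zariski topology generated by the sets $\{v:v(a)\geq0\}$. This space and its closed subsets are compact (not necessarily Hausdorff). The value of a tuple is the minimum of the values of its entries. Rational multiples of values are taken in the divisible hull of the value group.

A \emph{model} is an integral projective $R$-scheme $\XX$ with function field $K$. It has dimension at most $r$. Every $v\in\Zar(K/R)$ has a centre on $\XX$, and every point of $\XX$ is a centre. Any finitely many elements of $K$ define morphisms to $\PP^1$ on a suitable model. Such an element $a$ is regular at the centre of $v$ if and only if $v(a)\geq0$.

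For a nonzero coherent ideal $\mathcal J\subseteq\OO_\XX$, let $v(\mathcal J)$ be the least value of an element of its stalk at the centre of $v$. For $P\in\XX$, let $\II_P$ be the ideal of the reduced closure of $P$.

\begin{lemma}\label{lem:ideal}
For every $\mathcal J$ there is a rational $\eps>0$ such that each $v$ with $v(\mathcal J)>0$ satisfies $v(\II_P)\geq\eps\,v(\mathcal J)$ for some generic point $P$ of the zero set of $\mathcal J$.
\end{lemma}

\begin{proof}
The ideal $\mathcal J$ contains a product of $s$ such ideals $\II_P$, for some $s$. Take $\eps=1/s$.
\end{proof}

\begin{lemma}\label{lem:sections}
Let $\LL$ be ample on $\XX$, let $U\subseteq\XX$ be nonempty and open, and let $s\geq r$. There are nonzero sections $\sigma_0,\dots,\sigma_s$ of a power of $\LL$ whose nonvanishing loci have union $U$. Given finitely many regular functions $c$ on $U$, we can arrange that all $\sigma_jc$ are global sections.
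\end{lemma}

\begin{proof}
By prime avoidance, choose $\sigma_j$ to vanish outside $U$ but at no generic point of $U\cap\{\sigma_0=\dots=\sigma_{j-1}=0\}$. The dimension of the closure of this set drops at each step. Once the set is empty, repeat $\sigma_0$. Finally, replace the $\sigma_j$ by suitable high powers.
\end{proof}

Now fix a finite set $T\subseteq K^\times$ and put
$$\|v\|=\max\{-v(t):t\in T\cup\{1\}\}.$$
Suppose that $\|v\|>0$. We call $a\in K$ \emph{bounded at $v$} if $v(a)\geq-C\|v\|$ for some integer $C$. These elements form the valuation ring $\OO_v[T]$.

On the residue field $E$ of $\OO_v[T]$, the valuation $v$ induces a valuation whose value group is the convex hull of $\Z\|v\|$. Dividing by the largest convex subgroup not containing $\|v\|$ gives a valuation of rank one on $E$. We denote the completion by $\hat K_v$.

\begin{lemma}\label{lem:completion}
Let $f$ be a tuple of polynomials whose coefficients are bounded at $v$. If the reduction of $f$ has a zero in $\hat K_v$, then some point $y$ bounded at $v$ satisfies $v(f(y))\geq\|v\|$.
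\end{lemma}

\begin{proof}
By density there is a point over $E$ at which the rank one value of $f$ exceeds the class of $\|v\|$. Lift it to $\OO_v[T]$.
\end{proof}

\section{The approximation theorem}\label{sec:approx}

We keep $R$, $K$, $r$ and $T$. Let $S\subseteq\Zar(K/R)$, and let $f$ be a finite tuple of polynomials in $l$ variables over $K$. Throughout this section we work under the following hypotheses.

\begin{assumption}\label{ass}\leavevmode
\begin{enumerate}
\item[(T)] $S$ is compact, and $\|v\|>0$ for all $v\in S$.
\item[(B)] The coefficients of $f$ are bounded at every $v\in S$.
\item[(L)] For every $v\in S$ there is $y\in K^l$, bounded at $v$, with $v(f(y))\geq\|v\|$.
\end{enumerate}
\end{assumption}

\begin{lemma}\label{lem:model}
There are a model $\XX$, an effective Cartier divisor $\Delta$ with $v(\OO(-\Delta))=\|v\|$ for all $v$, an integer $C\geq1$, and an open set $U\subseteq\XX$ containing the centres of all $v\in S$, with the following property. If $P\in U$ and $\delta$ is a local equation of $\Delta$ at $P$, then there is $y_P\in K^l$ such that $\delta^Cy_P$, $\delta^{-1}f(y_P)$ and the coefficients of $\delta^Cf$ are regular at $P$.
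\end{lemma}

\begin{proof}
The condition $v(a)\geq-C\|v\|$ says that $v(at^{-C})\geq0$ for some $t\in T\cup\{1\}$. The condition $v(f(y))\geq\|v\|$ says that $v(tf(y))\geq0$ for all such $t$. Both are open in $v$. By compactness, finitely many points $y$ and one integer $C$ therefore witness (B) and (L).

Choose $\XX$ such that the elements of $T\cup\{1\}$ define a morphism to projective space, and such that the finitely many elements $at^{-C}$ and $tf_i(y)$ just considered define morphisms to $\PP^1$. Let $\Delta$ be the pullback of the hyperplane corresponding to $1$. Locally it is defined by $1/t$ for some $t\in T\cup\{1\}$. The stated property then holds at the centre of each $v\in S$, and it is open in $P$.
\end{proof}

We fix these data. The next lemma is the inductive step.

\begin{lemma}\label{lem:step}
Let $\eps>0$ be rational, and let $\mathcal P\subseteq U$ be a finite set of non-generic points, none of which specializes to another. There are $x\in K^l$, a rational $\eps'>0$ and a finite set $\mathcal P'$ of proper specializations of points of $\mathcal P$ with the following property. If $v\in S$ and $v(\II_P)\geq\eps\|v\|$ for some $P\in\mathcal P$, then
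$$v(f(x))\geq\tfrac12\|v\|\qquad\text{or}\qquad v(\II_{P'})\geq\eps'\|v\|\ \text{ for some }P'\in\mathcal P'.$$
\end{lemma}

\begin{proof}
Put $C'=C(1+\deg f)$ and choose an integer $j$ with $j\eps\geq C'+1$. The semilocal ring of $\XX$ at $\mathcal P$ has the points of $\mathcal P$ as its maximal ideals, and $\Delta$ has an equation $\delta$ in it. By the Chinese remainder theorem there is $x\in K^l$ with
$$\delta^Cx\equiv\delta^Cy_P\pmod{\mathfrak m_P^j}\qquad\text{for all }P\in\mathcal P.$$
Then $\delta^{C'}(f(x)-f(y_P))\in\mathfrak m_P^j$. Hence the entries of $f(x)$ lie in the stalk at $P$ of the sheaf
$$\mathcal F_P=\OO(-\Delta)+\II_P^j\,\OO(C'\Delta).$$
Let $\mathcal N_P$ be the coherent ideal of those functions that multiply all entries of $f(x)$ into $\mathcal F_P$. Its stalk at $P$ is the unit ideal.

Suppose that $v(\II_P)\geq\eps\|v\|$. By the choice of $j$, every element of the stalk of $\mathcal F_P$ at the centre of $v$ has value at least $\|v\|$. Therefore
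$$v(f(x))\geq\|v\|-v(\mathcal N_P).$$
So either $v(f(x))\geq\frac12\|v\|$, or $v(\II_P+\mathcal N_P)\geq\min\{\eps,\frac12\}\|v\|$. The zero set of $\II_P+\mathcal N_P$ consists of proper specializations of $P$. Lemma \ref{lem:ideal}, applied to these finitely many ideals, gives $\mathcal P'$ and $\eps'$.
\end{proof}

\begin{theorem}\label{thm:approx}
Under Assumption \ref{ass} there exist $x_1,\dots,x_r\in K^l$ such that every $v\in S$ satisfies
$$v(f(x_g))\geq\tfrac12\|v\|\qquad\text{for some }g\in\{1,\dots,r\}.$$
\end{theorem}

\begin{proof}
For $g=0,\dots,r$ we construct points $x_1,\dots,x_g$, a rational $\eps_g>0$ and a finite set $\mathcal P_g\subseteq\Delta$ of points whose closures have dimension at most $r-1-g$. They will have the property that each $v\in S$ either satisfies the conclusion with one of $x_1,\dots,x_g$, or satisfies $v(\II_P)\geq\eps_g\|v\|$ for some $P\in\mathcal P_g$.

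For $g=0$, apply Lemma \ref{lem:ideal} to $\OO(-\Delta)$. Suppose that $\mathcal P_g$ has been constructed. If $v\in S$ and $v(\II_P)>0$, then the centre of $v$ is a specialization of $P$, so $P\in U$. We may thus discard the points outside $U$. If $P$ specializes to $P'$, then $v(\II_P)\geq v(\II_{P'})$, so we may discard $P'$. Now Lemma \ref{lem:step} provides $x_{g+1}$, $\eps_{g+1}$ and $\mathcal P_{g+1}$. The set $\mathcal P_r$ is empty.
\end{proof}

Theorem \ref{thm:instance} is the case $R=\Z_p$, $T=\{1/p\}$.

\begin{remark}
One point does not suffice. Let $K=\Q_p(t)$, $R=\Z_p$, $T=\{1/p,t,1/t\}$ and $S=\{v:v(p)>0\}$. For $f(x)=(ptx,\ p(x-1)/t)$, condition (L) holds with $y=1$ if $v(t)\geq0$, and with $y=0$ otherwise. Since $\bigcap_{v\in S}\OO_v=\Z_p$, a single $x$ serving all $v$ would make both $tx$ and $(x-1)/t$ constant. This is impossible.
\end{remark}

\begin{remark}
Some loss of precision is necessary. On $K=\Q(s,t)$, let $v_1,\dots,v_m$ be the composites of the $s$-adic valuation with the $(t-i)$-adic valuations, $i=1,\dots,m$. Take $T=\{1/s\}$ and
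$$f(x)=\Big(\prod_{j=1}^m(x-j),\ \ s(x-t)\prod_{j=1}^m(t-j)^{-1}\Big).$$
Then $v_i(f(i))\geq v_i(s)$. Conversely, $v_i(f(x))\geq v_i(s)$ forces the $s$-adic residue of $x$ to be $i$. Full precision therefore requires $m$ points, although $r=2$.
\end{remark}

\section{Diagonal forms over complete fields}\label{sec:complete}

From now on we fix $d\geq2$. A \emph{diagonal form} over a field is a form $\sum a_ix_i^d$ with all $a_i\neq0$. It is \emph{isotropic} if it has a nontrivial zero, and \emph{universal} if it represents every element. If all diagonal forms in $N$ variables are universal, then all those in $N+1$ variables are isotropic.

In this section $E$ is a field of characteristic zero with a rank one valuation $w$, value group $\Gamma$ and completion $\hat E$.

\begin{lemma}\label{lem:universal}
An isotropic diagonal form $G$ over $\hat E$ is universal.
\end{lemma}

\begin{proof}
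Let $G(x)=0$ with $x_1\neq0$, and let $c\in\hat E$. For small $\lambda\neq0$ we have $1+c\lambda^d/(a_1x_1^d)=u^d$ with $u\in\hat E$. Then $G(ux_1,x_2,\dots)=c\lambda^d$.
\end{proof}

\begin{lemma}\label{lem:tame}
Suppose that $d$ is invertible in the residue field of $w$, and that diagonal forms in $N'$ variables over that field are isotropic. Then diagonal forms over $E$ in at least $|\Gamma/d\Gamma|\,N'$ variables are isotropic over $\hat E$.
\end{lemma}

\begin{proof}
Some $N'$ coefficients have the same value modulo $d\Gamma$. After scaling, they are units. A nontrivial zero of the reduced form is smooth, so it lifts by Hensel's lemma.
\end{proof}

The next proof uses the extension of Chevalley's theorem to prime powers, cf.~\cite{Schanuel}.

\begin{lemma}\label{lem:wild}
Suppose that $E$ has transcendence degree at most $n$ over $\Q_p$ and that $w$ extends $v_p$. Put $c=2d+2v_p(d)+1$. Every diagonal form $G$ over $E$ in $N\geq(d^n+1)dp^c$ variables is isotropic over $\hat E$.
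\end{lemma}

\begin{proof}
Normalize $w(p)=1$ and scale the coefficients so that $0\leq w(a_i)<d$. Let $V_m\subseteq E$ be the $\Q_p$-span of the monomials of degree at most $m$ in the $a_i$. For large $m$, its dimension is a polynomial in $m$ of degree at most $n$. We can thus fix $m$ with
$$\dim V_{md+1}\leq(d^n+1)\dim V_m.$$
The elements with $w\geq0$ form $\Z_p$-lattices $L\subseteq V_m$ and $L'\subseteq V_{md+1}$. In bases of these lattices, the map $G\colon L^N\to L'$ is given by $\rho=\dim V_{md+1}$ forms $g_j$ of degree $d$ over $\Z_p$ in $s=N\dim V_m$ variables. The polynomial
$$\Phi(z)=\prod_{j=1}^\rho\binom{g_j(z)-1}{p^c-1}$$
has degree less than $\rho dp^c\leq s$. Hence its alternating sum over $\{0,1\}^s$ vanishes. Its values there lie in $\Z_p$, and $\Phi(0)=\pm1$. So $\Phi(z)$ is a unit for some nonzero $z\in\{0,1\}^s$. By Lucas's theorem, $p^c$ divides every $g_j(z)$.

The corresponding $x\in L^N$ has $w(G(x))\geq c$, and $x_i\notin pL$ for some $i$. For this $i$ we have $w(a_ix_i^d)<2d$. By Hensel's lemma, $1-G(x)/(a_ix_i^d)=u^d$ for a unit $u\in\hat E$. Replacing $x_i$ by $ux_i$ gives a nontrivial zero.
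\end{proof}

\begin{proposition}\label{prop:local}
Let $E$ have transcendence degree at most $n$ over a field $k$.
\begin{enumerate}
\item Suppose that $w$ is trivial on $k$, and that diagonal forms in $N'$ variables are isotropic over all extensions of $k$ of transcendence degree less than $n$. Then diagonal forms over $E$ in $d^nN'$ variables are universal over $\hat E$.
\item Suppose that $k=\Q_p$ and that $w$ extends $v_p$. Then diagonal forms over $E$ in $N_0$ variables are universal over $\hat E$, where $N_0$ depends only on $d$ and $n$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{lem:universal} it suffices to prove isotropy. We use Abhyankar's inequality. In (1) it shows that $|\Gamma/d\Gamma|\leq d^n$ and that the residue field has transcendence degree less than $n$ over $k$, so Lemma \ref{lem:tame} applies.

In (2) it shows that $|\Gamma/d\Gamma|\leq d^{n+1}$ and that the residue field has transcendence degree at most $n$ over $\mathbb F_p$. The residue field is therefore $C_{n+1}$. Use Lemma \ref{lem:tame} if $p\nmid d$, and Lemma \ref{lem:wild} for the finitely many $p\mid d$.
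\end{proof}

\section{Function fields over $p$-adic fields}\label{sec:padic}

For $s\geq0$, let $\MM_s$ be the set of monomials of degree $\theta_s=(d-1)(s+2)$ in $s+1$ variables.

\begin{lemma}\label{lem:monomials}
Let $u\geq1$. Every monomial in $s+1$ variables of degree at least $u(d\theta_s-1)$ is divisible by $\mu^{(d-1)u}$ for some $\mu\in\MM_s$.
\end{lemma}

\begin{proof}
We have $d\theta_s-1\geq(d-1)(\theta_s+s+1)$. So the exponents $\nu_i$ of the monomial satisfy $\sum_i\lfloor\nu_i/((d-1)u)\rfloor\geq\theta_s$.
\end{proof}

\begin{theorem}\label{thm:padic}
There is $N_1=N_1(d,n)$ such that, for every prime $p$, every diagonal form in at least $N_1$ variables over a field $K$ of transcendence degree at most $n$ over $\Q_p$ is universal.
\end{theorem}

\begin{proof}
We use induction on $n$. By Proposition \ref{prop:local} and the induction hypothesis, there is $N'=N'(d,n)$ with the following property. If $E$ has transcendence degree at most $n$ over $\Q_p$ and carries a rank one valuation that is nonnegative on $\Z_p$, then diagonal forms over $E$ in $N'$ variables are universal over $\hat E$. (For $n=0$ only part (2) of the proposition is needed.)

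Put $J=\{1,\dots,n+1\}\times\{0,\dots,n+1\}$ and $s=|J|-1$, and index the variables of $\MM_s$ by $J$. Let
$$\Lambda=J\times\MM_s\times\{1,-1\},\qquad N_1=|\Lambda|\,N'.$$
We write $\lambda\in\Lambda$ as $(j,\mu,\epsilon)$ with $j=(g,\beta)$. A diagonal form in $N_1$ variables is a sum $G=\sum_\lambda G_\lambda$ of diagonal forms in disjoint sets of $N'$ variables. Let $c\in K$ be the element to be represented. We may assume that $K$ is finitely generated over $\Q_p$.

\smallskip
\emph{Step 1: approximation.}
Put $\pi=d^2p$. Let $R=\Z_p$ and $S=\{v:v(p)>0\}$, and let $T$ consist of $\pi^{-2}$, the coefficients of $G$ and their inverses. Let $f$ be the tuple of all $G_\lambda-\epsilon$.

For $v\in S$, the coefficients of $G$ are units of $\OO_v[T]$. So $f$ has a zero in $\hat K_v$, and Assumption \ref{ass} holds by Lemma \ref{lem:completion}. Theorem \ref{thm:approx} gives points $x_1,\dots,x_{n+1}$. For $\lambda$ with first index $g$, let $c_\lambda$ be the value of $G_\lambda$ at $x_g$. As $\|v\|\geq2v(\pi)$, each $v\in S$ admits $g$ such that
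$$v\big((c_\lambda-\epsilon)/\pi\big)\geq0\qquad\text{for all $\lambda$ with first index }g.$$

\emph{Step 2: passage to a graded ring.}
Choose a model $\XX$ on which all $(c_\lambda-\epsilon)/\pi$ define morphisms to $\PP^1$. Let $U_g$ be the open set where those with first index $g$ are regular. The $U_g$ cover the special fibre, and hence cover $\XX$ by properness.

Apply Lemma \ref{lem:sections} to each $U_g$. We obtain an ample $\LL$ and nonzero sections $\sigma_j$, $j\in J$, without common zero, such that
$$b_\lambda:=\sigma_j^dc_\lambda\in\epsilon\,\sigma_j^d+\pi A_d,\qquad\text{where }A_m=H^0(\XX,\LL^m).$$
Each $A_m$ is a finite free $\Z_p$-module. The ring $\bigoplus_{m\geq0}A_m$ is a finitely generated module over $\Z_p[\sigma_j:j\in J]$, say generated in degrees at most $m_0$.

Let $u\geq m_0$ be large and put $m=u\theta_s$. Then $A_{md+d}$ is spanned by products of a module generator and a monomial in the $\sigma_j$ of degree at least $md+d-m_0$. Such a monomial is divisible by some $\sigma_j^d$, and Lemma \ref{lem:monomials} applies to the quotient. Hence
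\begin{equation}\label{eq:onto}
A_{md+d}=\sum_{j,\mu}\sigma_j^d\,\mu(\sigma)^{(d-1)u}A_m.
\end{equation}

\emph{Step 3: Hensel's lemma.}
Consider the polynomial map
$$\Psi\colon A_m^\Lambda\to A_{md+d},\qquad\Psi(y)=\sum_\lambda b_\lambda y_\lambda^d,$$
and the point $y^0$ with $y^0_\lambda=\mu(\sigma)^u$. The terms with $\epsilon=1$ and $\epsilon=-1$ cancel modulo $\pi$, so $\Psi(y^0)\in\pi A_{md+d}$. By \eqref{eq:onto} and Nakayama's lemma, the linear map $D(z)=\sum b_\lambda(y^0_\lambda)^{d-1}z_\lambda$ is surjective. Moreover,
$$\pi^{-1}\Psi(y^0+dpz)=\pi^{-1}\Psi(y^0)+D(z)+p\,\Psi_1(z)$$
for a polynomial map $\Psi_1$ with integral coefficients. By Hensel's lemma, the image of $\Psi$ contains $\pi A_{md+d}$.

Let $\sigma$ be one of the $\sigma_j$. Every $\Psi(y)/\sigma^{md+d}$ is a value of $G$ over $K$, because $c_\lambda$ is a value of $G_\lambda$. Write $c=a/a'$ with $a,a'\in A_l$, and take $u$ so large that $m+1\geq l$. Then $\pi^daa'^{d-1}\sigma^{d(m+1-l)}$ lies in the image of $\Psi$. So $G$ represents $c\,(\pi a'/\sigma^l)^d$, and hence $c$.
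\end{proof}

\section{Reduction to projective space}\label{sec:proj}

In this section $k$ is a field of characteristic zero. A \emph{block} on $\PP^M_k$ is a finite family of forms in $k[t_0,\dots,t_M]$, of a common degree $e\geq1$, with no common zero in $\PP^M(\bar k)$. The ideal of a block contains a regular sequence of $M+1$ forms of degree $e$. Consequently:
\begin{equation}\label{eq:macaulay}
\text{the ideal of a block contains all forms of degree at least }(M+1)e.
\end{equation}
We say that $\sum b_ix_i^d$ \emph{consists of $B$ blocks} if all $b_i$ have the same degree and the family $(b_i)$ is a disjoint union of $B$ blocks.

\begin{proposition}\label{prop:reduction}
Let $n\geq0$ and $M=2n+1$. Assume that there are $N'$ and $B$ such that:
\begin{enumerate}
\item diagonal forms in $N'$ variables are isotropic over all extensions of $k$ of transcendence degree less than $n$;
\item every form consisting of $B$ blocks on $\PP^M_k$ has a nontrivial zero in $k(t_0,\dots,t_M)$ whose coordinates are forms of a common degree.
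\end{enumerate}
Then diagonal forms in $B(n+1)(M+1)d^nN'$ variables are isotropic over all extensions $K/k$ of transcendence degree at most $n$.
\end{proposition}

\begin{proof}
We may assume that $K/k$ is finitely generated. Write the given form as $G=\sum G_\lambda$, where each $G_\lambda$ has $d^nN'$ variables and $\lambda=(\alpha,g,\beta)$ with $1\leq\alpha\leq B$, $0\leq g\leq n$ and $0\leq\beta\leq M$.

Let $R=k$, let $T$ consist of the coefficients of $G$ and their inverses, and let $S=\{v:\|v\|>0\}$. By Proposition \ref{prop:local}(1) and Lemma \ref{lem:completion}, Theorem \ref{thm:approx} applies to the tuple of all $G_\lambda-1$. It gives points $x_1,\dots,x_n$. For $g\geq1$, let $c_\lambda$ be the value of $G_\lambda$ at $x_g$. For $g=0$, let $c_\lambda$ be a coefficient of $G_\lambda$. Then each $v\in\Zar(K/k)$ admits $g$ such that all $c_{(\alpha,g,\beta)}$ are $v$-units; for $v\notin S$ take $g=0$. If some $c_{(\alpha,g,\beta)}$ is zero, then this $g$ serves no $v$, and we replace that value by a coefficient of $G_\lambda$. So we may assume that all $c_\lambda\neq0$.

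By Hironaka's theorem there is a smooth model $\XX$ on which all $c_\lambda$ define morphisms to $\PP^1$. By generic projection we embed it in $\PP^M_k$. The open sets $U_g$ on which all $c_{(\alpha,g,\beta)}$ are units cover $\XX$. Lemma \ref{lem:sections} gives nonzero sections $\sigma_{g,\beta}$ of $\OO_\XX(e/d)$, for some arbitrarily large multiple $e$ of $d$, such that the $\sigma_{g,\beta}^dc_{(\alpha,g,\beta)}$ are global sections of $\OO_\XX(e)$. For fixed $\alpha$ these sections have no common zero on $\XX$.

For large $e$ they lift to forms $b_\lambda$ of degree $e$ on $\PP^M$, and $\XX$ is cut out by forms of degree $e$. For fixed $\alpha$ there are at least $M+1$ of the $b_\lambda$. Add to them, one after the other, general forms of degree $e$ vanishing on $\XX$. Each step lowers the dimension of the common zero set outside $\XX$. Hence the $b_\lambda$ with fixed $\alpha$ become a block.

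Choose a coordinate $t$ not vanishing identically on $\XX$. By (2), the form $\sum(b_\lambda/t^e)y_\lambda^d$ is isotropic over $k(\PP^M)$. The local ring of $\PP^M$ at the generic point of $\XX$ is regular, so it is dominated by a valuation ring with residue field $K$. Reducing a primitive zero, we find that $\sum c_\lambda y_\lambda^d$ is isotropic over $K$. Each $c_\lambda$ is a nonzero value of $G_\lambda$, so $G$ is isotropic.
\end{proof}

To verify (2) by the circle method, we shall need nonsingular $p$-adic solutions. We call a zero $(x_i)$ of $\sum b_ix_i^d$ \emph{regular of degree $m$} if the $x_i$ are forms of degree $m$ and the family $(b_ix_i^{d-1})$ is a block.

\begin{lemma}\label{lem:waring}
Let $A$ be a noetherian $\Q$-algebra of dimension at most $M$. Suppose that diagonal forms in $N_1$ variables are universal over every residue field of $A$. Let $(b_i)$ be a disjoint union of $(M+1)dN_1$ finite families, each generating the unit ideal. Then every element of $A$ has the form $\sum b_ix_i^d$ with $x_i\in A$.
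\end{lemma}

\begin{proof}
Taking the $(d-1)$-st difference of $X^d$ gives $\epsilon_0,\dots,\epsilon_{d-1}\in\Q^\times$ and $\gamma\in\Q$ with
$$\sum_\nu\epsilon_\nu(X+\nu)^d=X+\gamma.$$
Suppose that the variables used so far represent all elements of a proper ideal $\mathfrak a$. We start with $\mathfrak a=0$. Take forms $G_0,\dots,G_{d-1}$, each made of $N_1$ unused families. At each minimal prime of $\mathfrak a$, the form $G_\nu$ has at least $N_1$ nonzero coefficients, so it represents $\epsilon_\nu$ over the residue field. As $\epsilon_\nu\neq0$, such a representation is a smooth point. It therefore lifts to the artinian localization of $A/\mathfrak a$ at its minimal primes.

Clearing denominators, we obtain vectors $y_\nu$ over $A$ and an element $\sigma$ outside these primes with $G_\nu(y_\nu)\equiv\epsilon_\nu\sigma^d\pmod{\mathfrak a}$. For every $a\in A$,
$$\sum_\nu G_\nu\big((a+\nu)y_\nu\big)\equiv\sigma^d(a+\gamma)\pmod{\mathfrak a}.$$
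So the old and new variables together represent all of $\mathfrak a+\sigma^dA$. The quotient by this ideal has smaller dimension than $A/\mathfrak a$. After at most $M+1$ steps we reach the unit ideal.
\end{proof}

\begin{corollary}\label{cor:regular}
There is $B_1=B_1(d,M)$ such that over every finite extension $k$ of any $\Q_p$, every form consisting of at least $B_1$ blocks on $\PP^M_k$ has a regular zero.
\end{corollary}

\begin{proof}
Assign $1+(M+1)dN_1(d,M)$ blocks to each chart $t_j\neq0$. On this chart, set the variables of the first block equal to $1$. By Theorem \ref{thm:padic} and Lemma \ref{lem:waring}, the other blocks represent the negative of the resulting value. Homogenize all these zeros to one large degree, using $t_j$ for the $j$-th chart, and set any remaining variables equal to zero. The first block assigned to the chart $t_j\neq0$ shows that the $b_ix_i^{d-1}$ have no common zero there.
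\end{proof}

\begin{lemma}\label{lem:nonsingular}
Let $G=\sum_{\mu\in\MM_M}G_\mu$ be a sum of forms in disjoint variables, with coefficients of degree $e$. Suppose that each $G_\mu$ has a regular zero of degree at most $m_1$. Let $m=u\theta_M\geq M(e+dm_1)$. Then $G$, viewed as a map from tuples of forms of degree $m$ to forms of degree $md+e$, has a zero at which its differential is surjective.
\end{lemma}

\begin{proof}
Let $x^{(\mu)}$ be the regular zero of $G_\mu$, of degree $m_\mu$. Choose a monomial $s_\mu$ of degree $m-m_\mu$ dividing $\mu(t)^u$. Then $(s_\mu x^{(\mu)})_\mu$ is a zero of $G$ of degree $m$. By \eqref{eq:macaulay}, the image of the differential at this point contains every multiple of $s_\mu^{d-1}$ of degree $md+e$. By Lemma \ref{lem:monomials}, these multiples span all forms of that degree.
\end{proof}

\section{Exponential sums over polynomials}\label{sec:sums}

Let $k$ be a number field with ring of integers $\mathfrak o$. Let $A_m$ be the lattice of forms of degree $m$ in $\mathfrak o[t_0,\dots,t_M]$, and let $\rho_m$ be its rank over $\Z$. Fix $\Z$-bases of these lattices. The \emph{box of size $H$} consists of the elements with coordinates in $[-H,H]$, where $H$ is a large integer. We write $\ee(x)=\exp(2\pi ix)$. Integrals over $\alpha\in\operatorname{Hom}(A_m,\R/\Z)$ are taken with the Haar probability measure.

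We call a constant \emph{uniform} if it depends only on $k$, $d$ and $M$. Implied constants may depend on all fixed data, including $m$ and $\eps>0$.

\subsection{Products of polynomials}

\begin{lemma}\label{lem:product}
There is a uniform $C_0$ with the following property. Let $1\leq m\leq m'\leq dm$. If $U\subseteq A_m\otimes\R$ and $U'\subseteq A_{m'}\otimes\R$ are subspaces of codimension at most $c$, then the span of $UU'$ has codimension at most $C_0c$ in $A_{m+m'}\otimes\R$.
\end{lemma}

\begin{proof}
The graded ring $\bigoplus A_m\otimes\C$ is a product of $[k:\Q]$ polynomial rings over $\C$. Intersecting with the factors, it suffices to treat one of them. Fix a monomial order. All but at most $c$ monomials of degree $m$ are leading monomials of elements of $U$, and likewise for $U'$.

Put $\tau=m/(m+m')\in[1/(d+1),1/2]$. By rounding, write each exponent vector $\gamma$ of degree $m+m'$ as $\gamma'+\gamma''$, with nonnegative integer vectors of degrees $m$ and $m'$ such that $\|\gamma'-\tau\gamma\|_\infty<1$. Each of $\gamma'$ and $\gamma''$ determines $\gamma$ up to $(2d+2)^{M+1}$ possibilities. Hence all but $2(2d+2)^{M+1}c$ monomials of degree $m+m'$ are leading monomials of elements of $UU'$.
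\end{proof}

We use the following theorem. It is the $\ell^{2s}L^{2s}$ case of the decoupling inequality \cite[Theorem 1.1]{GOZZ}, applied in the standard way to an exponential sum with one frequency in each cube.

\begin{theorem}[Guo--Oh--Zhang--Zorin-Kranich]\label{thm:decoupling}
Let $Q$ be a $\rho$-tuple of integral quadratic forms in $D$ variables. Let $\mathfrak d(D',\rho')$ be the least number of variables on which a tuple $L'\circ Q\circ L$ depends, where $L$ and $L'$ are real square matrices of ranks $D'$ and $\rho'$. For an integer $s\geq1$ put
$$\Gamma=\max_{0\leq D'\leq D,\ 0\leq\rho'\leq\rho}\Big((2s-2)D'-(s-1)\mathfrak d(D',\rho')-2(\rho-\rho')\Big).$$
Then the system $\sum_{i=1}^s(z_i,Q(z_i))=\sum_{i=s+1}^{2s}(z_i,Q(z_i))$ has $\ll H^{D+\Gamma+\eps}$ solutions with $z_i\in\Z^D$ and $|z_i|\leq H$.
\end{theorem}

Call a random element of $A_l$, depending on $H$, \emph{$j$-spread} if its coordinates are $O(H^j)$ and it takes each value with probability $\ll H^{-j\rho_l+\eps}$ for every $\eps>0$. Its law is then $\ll H^\eps$ times the uniform law on a box of size $O(H^j)$. When bounding a probability from above, we may therefore replace it by a uniformly distributed element, at the cost of a factor $H^\eps$.

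\begin{lemma}\label{lem:bilinear}
There is a uniform $s$ with the following property. Let $1\leq m\leq m'\leq dm$, and let $x_i\in A_m$ and $y_i\in A_{m'}$ be independent and $1$-spread. Then $\sum_{i=1}^{2s}x_iy_i$ is $2$-spread.
\end{lemma}

\begin{proof}
We may assume that all $x_i,y_i$ are uniform on boxes of the same size $O(H)$. Apply Theorem \ref{thm:decoupling} to $Q(x,y)=xy$, with $D=\rho_m+\rho_{m'}$, $\rho=\rho_{m+m'}$ and $s\geq2C_0+1$.

Given $D'$ and $\rho'$, put $c=D-D'+\mathfrak d(D',\rho')$. By the definition of $\mathfrak d$, there are $\rho'$ independent linear functionals on $A_{m+m'}\otimes\R$ that vanish on $Q(W)$, for some subspace $W$ of codimension at most $c$. Let $U$ and $U'$ be the intersections of $W$ with $A_m\otimes\R$ and $A_{m'}\otimes\R$. The functionals vanish on $UU'$, so $\rho'\leq C_0c$ by Lemma \ref{lem:product}. The corresponding term in $\Gamma$ is at most
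$$(2s-2)D-2\rho-(s-1)c+2\rho'\leq(2s-2)D-2\rho.$$
So the system in Theorem \ref{thm:decoupling} has $\ll H^{(2s-1)D-2\rho+\eps}$ solutions. By the Cauchy--Schwarz inequality, the same bound holds if the two sides are required to differ by a given vector. Sum over the $O(H^D)$ possible linear parts of this vector. It follows that $\sum_{i\leq s}x_iy_i-\sum_{i>s}x_iy_i$ takes each value with probability $\ll H^{-2\rho+\eps}$. The signs are immaterial, since the boxes are symmetric.
\end{proof}

Fix $m\geq1$. Let $h,h_1,h_2,\dots$ be independent random elements of $A_m$, each the difference of two independent uniform elements of the box of size $H$. For $\alpha\in\operatorname{Hom}(A_{jm},\R/\Z)$ put
$$g_j(\alpha)=\EE\,\ee\big(\alpha(h_1\cdots h_j)\big).$$
Averaging over $h_j$ first shows that $0\leq g_j\leq1$.

\begin{lemma}\label{lem:multilinear}
For $1\leq j\leq d$ there is a uniform $s_j$ such that a sum of $s_j$ independent copies of $h_1\cdots h_j$ is $j$-spread.
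\end{lemma}

\begin{proof}
Take $s_1=1$. Let $j\geq2$ and $\rho=\rho_{jm}$. By Fourier inversion it suffices to show that $\int g_j^{s_j}\ll H^{-j\rho+\eps}$.

Let $\eta$ be a sum of $s_{j-1}$ independent copies of $h_1\cdots h_{j-1}$. By induction it is $(j-1)$-spread. By Jensen's inequality,
$$g_j(\alpha)^{s_{j-1}}\leq\EE\,\ee(\alpha(h\eta)).$$
Put $B=2s(j-1)$ and $s_j=Bs_{j-1}$, with $s$ as in Lemma \ref{lem:bilinear}. Then $\int g_j^{s_j}$ is at most the probability that $B$ independent copies of $h\eta$ have sum zero.

Let $y=\sum_{i=0}^{j-2}H^iy_i$, where the $y_i\in A_{(j-1)m}$ are independent differences of two uniform elements of the box of size $CH$. If $C$ is large, expansion in base $H$ shows that $y$ takes every value of $\eta$ with probability $\gg H^{-(j-1)\rho_{(j-1)m}}$. At the cost of a factor $H^\eps$, we may therefore replace $\eta$ by $y$.

Put $\phi(\alpha)=\EE\,\ee(\alpha(hy_0))$. For fixed $h$, the average of $\ee(\alpha(hy))$ is a product of $j-1$ factors in $[0,1]$, one for each $y_i$. Hence
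$$0\leq\EE\,\ee(\alpha(hy))\leq\min_{0\leq i\leq j-2}\phi(H^i\alpha).$$
It follows that
$$\int g_j^{s_j}\ll H^\eps\int\prod_{i=0}^{j-2}\phi(H^i\alpha)^{2s}\,d\alpha=H^\eps\Pr\Big(\sum_{i=0}^{j-2}H^i\xi_i=0\Big),$$
where the $\xi_i$ are independent sums of $2s$ copies of $hy_0$. By Lemma \ref{lem:bilinear} they are $2$-spread, so we may take them uniform on a box of size $O(H^2)$.

In each coordinate, the equation $\sum H^i\xi_i=0$ successively determines $\xi_0,\dots,\xi_{j-3}$ modulo $H$, and then determines $\xi_{j-2}$. It thus holds with probability $\ll H^{j-2}H^{-2(j-1)}=H^{-j}$. There are $\rho$ independent coordinates, which gives the claim.
\end{proof}

\subsection{Sums attached to blocks}

We now consider blocks with coefficients in $A_e$. Fix $m\geq Me$ and put $\rho=\rho_{md+e}$. Let each variable $x_i$ be an independent random element $u_1+\dots+u_d$ of $A_m$, where the $u_l$ are independent and uniform on the box of size $H$. For a block $I$ and $\alpha\in\operatorname{Hom}(A_{md+e},\R/\Z)\cong(\R/\Z)^\rho$, put
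$$F_I(\alpha)=\prod_{i\in I}\EE\,\ee\big(\alpha(b_ix_i^d)\big).$$
By \eqref{eq:macaulay}, the subgroup $\sum_{i\in I}b_iA_{md}$ has finite index in $A_{md+e}$.

\begin{lemma}\label{lem:meanvalue}
With the uniform constant $s^*=2^ds_d$, we have $\int|F_I|^{s^*}\ll H^{-d\rho+\eps}$.
\end{lemma}

\begin{proof}
Apply the Cauchy--Schwarz inequality once in each of $u_1,\dots,u_d$. The $d$-fold difference of $x^d$ is $d!\,h_1\cdots h_d$, so
$$\big|\EE\,\ee(\alpha(b_ix_i^d))\big|^{2^d}\leq g_d\big(\alpha(d!\,b_i\,\cdot)\big).$$
The integral is therefore at most $\Pr(\sum_{i\in I}b_i\xi_i=0)$, where the $\xi_i\in A_{md}$ are independent and $d$-spread by Lemma \ref{lem:multilinear}. This is a linear system of rank $\rho$. For uniform elements of a box of size $O(H^d)$, it holds with probability $\ll H^{-d\rho}$.
\end{proof}

\begin{lemma}\label{lem:weyl}
There is $C$, not necessarily uniform, with the following property. If $Y\geq2$ and $|F_I(\alpha)|\geq1/Y$, then there is a positive integer $q\leq Y^C$ such that $q\alpha$ lies within $Y^CH^{-d}$ of $0$.
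\end{lemma}

\begin{proof}
We use Weyl's inequality in the following form \cite[Proposition 4.3]{GT}. If a real polynomial of degree $d$ with leading coefficient $\vartheta$ has exponential sum of modulus at least $\delta L$ over $L$ consecutive integers, where $0<\delta<1/2$, then $q\vartheta$ lies within $\delta^{-O(1)}L^{-d}$ of an integer for some $1\leq q\leq\delta^{-O(1)}$.

Fix $i\in I$ and a nonzero $z\in A_m$. For some choice of $u_2,\dots,u_d$, the average of $\ee(\alpha(b_ix_i^d))$ over $u_1$ has modulus at least $1/Y$. Split the box into $O(H^{\rho_m-1})$ progressions with difference $z$, each of length $O(H)$. On one of them the sum has modulus $\gg H/Y$. So $q\,\alpha(b_iz^d)$ lies within $Y^{O(1)}H^{-d}$ of an integer for some $q\leq Y^{O(1)}$.

By polarization, finitely many elements $b_iz^d$ generate a subgroup of finite index in $A_{md+e}$. Multiply the corresponding integers $q$ and this index.
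\end{proof}

Let $G=\sum b_ix_i^d$ consist of at least $s^*+1$ blocks. In coordinates, $G$ is a $\rho$-tuple of integral forms of degree $d$. For a point $a/q\in(\Q/\Z)^\rho$ of order $q$ and for $\gamma\in\R^\rho$, put
$$\mathfrak s(a/q)=\EE_{x\bmod q}\,\ee\big(a\cdot G(x)/q\big),\qquad\mathfrak j(\gamma)=\EE\,\ee\big(\gamma\cdot G(\tilde x)\big).$$
Here the coordinates of $\tilde x$ are independent sums of $d$ independent uniform elements of $[-1,1]$.

\begin{proposition}\label{prop:circle}
The series $\mathfrak S=\sum\mathfrak s(a/q)$ and the integral $\mathfrak J=\int\mathfrak j(\gamma)\,d\gamma$ converge absolutely. As $H\to\infty$,
$$\Pr(G(x)=0,\ x\neq0)=H^{-d\rho}\big(\mathfrak S\mathfrak J+o(1)\big).$$
\end{proposition}

\begin{proof}
We have $\Pr(G(x)=0)=\int F$, where $F$ is the product of all $F_I$. Write $F=F'F''$, where $F'$ involves $s^*$ blocks and $F''$ involves the others. Factor $\mathfrak s=\mathfrak s'\mathfrak s''$ and $\mathfrak j=\mathfrak j'\mathfrak j''$ accordingly. By H\"older's inequality and Lemma \ref{lem:meanvalue},
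\begin{equation}\label{eq:holder}
\int|F'|\ll H^{-d\rho+\eps}.
\end{equation}
The variables belonging to $F''$ all vanish with probability $O(1/H)$. So \eqref{eq:holder} also gives $\Pr(x=0)=o(H^{-d\rho})$.

Put $Y=H^{1/(2\rho+4)}$. Let $\mathfrak M$ be the set of $\alpha=a/q+\beta$ with $q\leq Y$ and $|\beta|\leq YH^{-d}$. For large $H$ these boxes are disjoint, and their total measure is $\ll Y^{2\rho+1}H^{-d\rho}$. By Lemma \ref{lem:weyl}, $|F''|\leq Y^{-1/C}$ outside $\mathfrak M$. By \eqref{eq:holder}, the complement of $\mathfrak M$ therefore contributes $o(H^{-d\rho})$.

On $\mathfrak M$, splitting into residue classes modulo $q$ and comparing sums with integrals gives
$$F(a/q+\beta)=\mathfrak s(a/q)\,\mathfrak j(H^d\beta)+O(Y^2/H),$$
and likewise for $F'$. The error terms contribute $o(H^{-d\rho})$. It remains to prove absolute convergence.

Integrating $|F'|$ over $\mathfrak M$ and using \eqref{eq:holder}, we obtain
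$$\sum_{q\leq Y}\sum_a|\mathfrak s'(a/q)|\cdot\int_{|\gamma|\leq Y}|\mathfrak j'(\gamma)|\,d\gamma\ll Y^\eps.$$
Both factors are $\gg1$, so each is $\ll Y^\eps$. Next, $\mathfrak s''(a/q)$ and $\mathfrak j''(\gamma)$ are the limits of $F''(a/q)$ and $F''(H^{-d}\gamma)$ as $H\to\infty$. Lemma \ref{lem:weyl} thus gives
$$|\mathfrak s''(a/q)|\ll q^{-1/C},\qquad|\mathfrak j''(\gamma)|\ll(1+|\gamma|)^{-1/C}.$$
Summing over dyadic ranges completes the proof.
\end{proof}

\begin{corollary}\label{cor:almostall}
For all but finitely many primes $p$, the map $G$ from tuples in $A_m\otimes\Z_p$ to $A_{md+e}\otimes\Z_p$ is surjective.
\end{corollary}

\begin{proof}
By absolute convergence, $\sum_{j\geq1}\sum_a|\mathfrak s(a/p^j)|<1$ for almost all $p$. For such $p$, Fourier inversion shows that $G$ takes every value modulo every $p^j$. Conclude by compactness.
\end{proof}

\section{Function fields over number fields}\label{sec:number}

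\begin{theorem}\label{thm:blocks}
Let $k$ be a number field, and assume that $k$ is totally imaginary or that $d$ is odd. There is $B=B(k,d,M)$ such that every form consisting of $B$ blocks on $\PP^M_k$ has a nontrivial zero whose coordinates are forms of a common degree.
\end{theorem}

\begin{proof}
Put $B_2=\max\{B_1(d,M),\ M+s^*+2\}$ and $B=|\MM_M|\,B_2$. Write the form as $G=\sum_{\mu\in\MM_M}G_\mu$, where each $G_\mu$ consists of $B_2$ blocks. Clearing denominators, we may assume that the coefficients lie in $A_e$. By Proposition \ref{prop:circle}, it suffices to find $m\geq Me$ for which $\mathfrak S>0$ and $\mathfrak J>0$.

\smallskip
\emph{The finite places.}
Put $m_0=Me$. Choose blocks $I_0,\dots,I_M$ of $G_\mu$ and set $x_i=t_j^{m_0}$ for $i\in I_j$. The corresponding forms $b_ix_i^{d-1}$ have no common zero. At least $s^*+1$ blocks of $G_\mu$ remain. By Corollary \ref{cor:almostall}, they represent the negative of the resulting value over $\Z_p$ for almost all $p$. So $G_\mu$ has a regular zero of degree $m_0$ over almost all completions $k_{\mathfrak p}$.

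At the finitely many other primes $\mathfrak p$, it has a regular zero by Corollary \ref{cor:regular}. Hence there is one bound $m_1$ for the degrees of all these zeros. By Lemma \ref{lem:nonsingular}, there is a single $m\geq Me$ for which $G$ has, for every $p$, a zero over $A_m\otimes\Q_p$ with surjective differential. By homogeneity we may take this zero to be integral.

Fix this $m$. We have the absolutely convergent product
$$\mathfrak S=\prod_p\ \lim_{j\to\infty}p^{j\rho}\Pr_{x\bmod p^j}\big(G(x)\equiv0\bmod p^j\big).$$
By Hensel's lemma each factor is positive. Therefore $\mathfrak S>0$.

\smallskip
\emph{The infinite places.}
We argue by dimension, as in Schmidt's work \cite{Schmidt}. The real zeros of $G$ form an algebraic cone $Z$, and we claim that it has codimension at most $\rho$. If $k$ is totally imaginary, then $Z$ is a complex cone cut out by $\rho/2$ equations. If $d$ is odd, then $Z$ meets every linear subspace of dimension $\rho+1$ nontrivially, by the Borsuk--Ulam theorem. In both cases the claim follows.

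So $Z$ contains a smooth piece of codimension at most $\rho$ close to the origin, where the density of $\tilde x$ is bounded below. Considering tubular neighbourhoods of this piece, we get
$$\Pr(|G(\tilde x)|\leq\delta)\gg\delta^\rho\qquad\text{as }\delta\to0.$$
Since $\mathfrak j$ is integrable, $G(\tilde x)$ has a continuous density, whose value at $0$ is $\mathfrak J$. Therefore $\mathfrak J>0$.
\end{proof}

\begin{theorem}\label{thm:number}
Let $k$ be a number field, and assume that $k$ is totally imaginary or that $d$ is odd. For every $n$ there is $N_2=N_2(k,d,n)$ such that diagonal forms of degree $d$ in at least $N_2$ variables are isotropic over all fields of transcendence degree at most $n$ over $k$.
\end{theorem}

\begin{proof}
We use induction on $n$ and Proposition \ref{prop:reduction}. Its hypothesis (1) is vacuous for $n=0$, and is the induction hypothesis otherwise. Its hypothesis (2) is Theorem \ref{thm:blocks}.
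\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We use the classical reduction to diagonal forms. Suppose that for every $d$, diagonal forms of degree $d$ in $\psi(d)$ variables are isotropic over a field $K$. Brauer \cite{Brauer} proved that any forms of degrees $d_1,\dots,d_h$ over $K$ in sufficiently many variables then have a common nontrivial zero. Birch's argument \cite{Birch57} gives the same statement with all degrees restricted to odd ones; see \cite{LS} for this formulation. In both cases the number of variables depends only on $\psi$ and the $d_i$. (This also follows by compactness, since the hypothesis is preserved under ultraproducts.)

The required function $\psi$ is provided by Theorem \ref{thm:padic} in case (P), and by Theorem \ref{thm:number} in cases (C) and (O).
\end{proof}

\begin{remark}
In the terminology of \cite{BDS} and \cite{LS}, the fields $K$ in cases (P) and (C) are Brauer fields, and every field of finite transcendence degree over $\Q$ is a Birch field. The theorems of those papers on Zariski density of rational points, for varieties defined by forms of high strength, therefore apply to them.
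\end{remark}

\begin{remark}
In even degree some hypothesis on $K$ is necessary, since $x_1^d+\dots+x_N^d$ is anisotropic over every formally real field. Our proof does not cover even degrees over nonreal finitely generated fields that contain no totally imaginary number field, such as the function field of the conic $x^2+y^2=-1$ over $\Q$.
\end{remark}

\end{document}
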